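\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\HM}{\widehat{HM}}

\begin{document}

\title{From smooth to symplectic sliceness}
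\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smoothly slice knot of contact width greater than $-1$ is Lagrangian slice, and in particular ribbon. On this class of knots, sliceness is detected by a single Fr{\o}yshov invariant. The conjecture of Cornwell, Ng, and Sivek on Lagrangian sliceness thus remains open only for knots of width exactly $-1$. In arbitrary genus, we show that every link attaining equality in the slice-Bennequin inequality is ribbon concordant to a quasipositive link. This turns the question of whether such links are quasipositive into a cancellation problem in the braid group, whose first case we solve.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Knots that bound Lagrangian or symplectic disks in $B^4$ are ribbon. Any method that produces such a disk from an arbitrary smooth one therefore also proves cases of the slice-ribbon conjecture. In this article we give two such methods, both based on holomorphic exceptional spheres. Our main result involves the contact width $w$ and the Fr{\o}yshov invariant $h$, which are recalled below.

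\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a knot with $w(K)>-1$. The following are equivalent.
\begin{enumerate}
\item $K$ is Lagrangian slice.
\item $K$ is ribbon.
\item $K$ is smoothly slice.
\item $h(S^3_{+1}(K))=0$.
\end{enumerate}
\end{theorem}

\noindent The implication (4)$\Rightarrow$(2) produces a ribbon disk from the vanishing of one Floer-theoretic invariant, with no disk given in advance.

\subsection{Context}

For a transverse link $\T\subset(S^3,\xi_\st)$, let $\chi_4(\T)$ be the largest Euler characteristic of a smooth oriented surface in $B^4$ with boundary $\T$ and no closed components. The slice-Bennequin inequality \cite{Ru93} states that
\begin{equation}\label{eq:SB}
\slk(\T)\le -\chi_4(\T).
\end{equation}
Closures of quasipositive braids attain equality. Whether equality characterizes quasipositivity is asked in \cite[Question 7.3]{EVHM}, \cite[Question 1.12]{HIK}, and \cite[Problem 1.70]{K3}. Its Legendrian counterpart for disks is the following conjecture, in which a knot type is \emph{Lagrangian slice} if some Legendrian representative bounds a Lagrangian disk in $(B^4,\omega_\st)$.

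\begin{conjecture}[Cornwell--Ng--Sivek \cite{CNS}]\label{conj:CNS}
A smoothly slice knot with $\overline{\tb}=-1$ is Lagrangian slice.
\end{conjecture}

The conjecture was checked through $14$ crossings in \cite{CNS}. Mark and Tosun \cite{MT} reduced it to quasipositivity of the transverse pushoff. Breen and Zupan characterized Lagrangian sliceness by derivative links \cite{BZ1}, and used this to prove the conjecture for knots bounding \emph{star-shaped} ribbon disks \cite{BZ2}. The latter is the closest earlier result. It requires a ribbon disk of a special form as input, and so does not address the slice-ribbon content of the conjecture. For Seifert surfaces, Iida and Suzuki \cite{IS} recently proved that link types attaining the Bennequin bound are strongly quasipositive.

We do not settle Conjecture~\ref{conj:CNS} or \cite[Problem 1.70]{K3} in full. The next two subsections say what we prove and what remains.

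\subsection{Thick knots}

The \emph{contact width} $w(K)$, due to Etnyre and Honda \cite{EH05}, is the supremum of the dividing slopes of convex tori in $(S^3,\xi_\st)$ bounding a solid torus with core $K$. It satisfies $\overline{\tb}(K)\le w(K)\le\overline{\tb}(K)+1$. The knots in Conjecture~\ref{conj:CNS} thus have $-1\le w\le 0$, and Theorem~\ref{thm:main} proves the conjecture unless $w=-1$. That remaining case may well be the typical one. Still, infinitely many slice knots have $w>-1$, by work of Yasui \cite{Ya} and McCullough \cite{McC}.

Our argument applies to individual Legendrian representatives.

\begin{definition}
A Legendrian knot is \emph{thickenable} if its standard neighborhood lies in the interior of a solid torus with the same core and with convex boundary of strictly larger slope.
\end{definition}

\begin{theorem}\label{thm:thick}
Let $\Lambda\subset(S^3,\xi_\st)$ be a thickenable Legendrian knot with $\tb(\Lambda)=-1$ and knot type $K$. If $h(S^3_{+1}(K))=0$, then $\Lambda$ bounds a Lagrangian disk in $(B^4,\omega_\st)$.
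\end{theorem}

\noindent By \cite{BRW} such a knot is regularly slice, and by \cite{BZ1} it then has a Legendrian $R$-link derivative. We also obtain a slice-Bennequin inequality for the contact width.

\begin{corollary}\label{cor:width}
Every knot $K$ either is Lagrangian slice or satisfies $w(K)\le 2g_4(K)-1$.
\end{corollary}

\begin{remark}
Under the graded isomorphism between monopole and Heegaard Floer homology (see \cite{Ra} and the references there), condition (4) of Theorem~\ref{thm:main} reads $V_0(K)=0$. For this condition the bound $w>-1$ is optimal. The $2$-twisted positive Whitehead double of $T_{2,3}$ has a representative with $\tb=-1$, obtained by adding a full twist to the Legendrian double of the max-tb trefoil. It has $\tau=0$ and is not slice \cite{HO}. Since its genus is one, it has $V_0=0$ \cite{Sa}.
\end{remark}

To prove Theorem~\ref{thm:thick} we attach a $(-1)$-framed symplectic handle with symplectic co-core, as in the work of Gay \cite{Gay} and Wendl \cite{We}. In \cite{CET,MT} such co-cores serve as the slice disks. Here the disk instead comes from an exceptional sphere that meets the co-core once. That sphere is supplied by Taubes' theory \cite{Ta96}, whose use to replace smooth exceptional spheres by symplectic ones is well known.

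\subsection{Quasipositivity up to concordance}

Our other results hold in every genus and make no assumption on width. A \emph{positive} (resp.\ \emph{negative}) \emph{band} is a conjugate of $\sigma_1$ (resp.\ $\sigma_1^{-1}$), and a braid is \emph{quasipositive} if it is a product of positive bands. Let $\iota:B_n\to B_{n+r}$ add $r$ trivial strands.

\begin{definition}
Positive bands $x_1,\dots,x_r\in B_{n+r}$ form a \emph{fusion} if their transpositions, viewed as the edges of a graph on $\{1,\dots,n+r\}$, connect each of the last $r$ vertices to one of the first $n$.
\end{definition}

\noindent A fusion gives a ribbon concordance, with $r$ births and $r$ saddles, from the closure of $\beta\in B_n$ to the closure of $\iota(\beta)x_1\cdots x_r$.

\begin{theorem}\label{thm:conc}
The transverse closure of $\beta\in B_n$ attains equality in \eqref{eq:SB} if and only if $\iota(\beta)x_1\cdots x_r$ is quasipositive for some $r\ge 0$ and some fusion $x_1,\dots,x_r$. In particular, every knot with $\overline{\slk}=2g_4-1$ is concordant to a quasipositive knot.
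\end{theorem}

So \cite[Problem 1.70]{K3} on the slice-Bennequin inequality has a positive answer up to concordance. Moreover, its version for fixed transverse links is equivalent to the following question, in which no smooth surface appears.

\begin{question}\label{q:cancel}
If $x_1,\dots,x_r$ is a fusion and $\iota(\beta)x_1\cdots x_r$ is quasipositive, is $\beta$ quasipositive?
\end{question}

\noindent A positive answer would imply Conjecture~\ref{conj:CNS}, and the slice-ribbon conjecture for all knots with $\overline{\slk}=-1$. The next theorem contains the case $r=1$.

\begin{theorem}\label{thm:onecap}
Let $\beta\in B_n$. Suppose that $\iota(\beta)\in B_{n+1}$ is a product of bands, of which exactly one is negative and at least one has an end on the last strand. Then $\beta$ is quasipositive.
\end{theorem}

Orevkov \cite{Or} used holomorphic curves to show that positive destabilization preserves quasipositivity. Theorem~\ref{thm:onecap} gives a companion statement for negative Markov moves, which can change the transverse type.

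\begin{corollary}\label{cor:markov}
Let $\beta,\beta'\in B_n$, and suppose that $\iota(\beta)\sigma_n^{-1}$ and $\iota(\beta')\sigma_n^{-1}$ are conjugate. Then $\beta$ is quasipositive if and only if $\beta'$ is.
\end{corollary}

\subsection{Organization}
Section~\ref{sec:background} states the results we quote. Section~\ref{sec:thick} proves Theorem~\ref{thm:thick}, and from it Theorem~\ref{thm:main} and Corollary~\ref{cor:width}. Section~\ref{sec:conc} proves Theorem~\ref{thm:conc}. Section~\ref{sec:onecap} proves Theorem~\ref{thm:onecap} and Corollary~\ref{cor:markov}. The last three sections are independent of one another.

\section{Background}\label{sec:background}

\subsection{Solid tori}\label{subsec:tori}

On the boundary of a knot neighborhood, a curve homologous to $p$ Seifert longitudes plus $q$ meridians has slope $q/p$. The standard neighborhood of a Legendrian knot $\Lambda$ has dividing slope $\tb(\Lambda)$.

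We use Honda's classification \cite{Ho}. A tight solid torus with convex boundary contains boundary-parallel convex tori with two dividing curves of every smaller rational slope. When that slope is an integer $n$, the torus bounds the standard neighborhood of a Legendrian knot with $\tb=n$. Hence a knot with $w(K)>n$ has a thickenable representative with $\tb=n$.

\subsection{Quasipositivity}

The transverse closure of $\beta\in B_n$ has $\slk=e(\beta)-n$, where $e(\beta)$ is the exponent sum. A factorization of $\beta$ into $m$ bands determines a \emph{braided surface} in $B^4$, which is a ribbon surface built from $n$ disks and $m$ bands \cite{Ru83b}. If all bands are positive, it realizes $\chi_4$ by \eqref{eq:SB}. In particular, quasipositive slice knots are ribbon.

\begin{theorem}[\cite{Ru83a,BO,Or,OS}]\label{thm:BO}
A braid is quasipositive if and only if its transverse closure bounds a properly embedded symplectic surface in $(B^4,\omega_\st)$.
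\end{theorem}

\begin{theorem}[{\cite[Corollary 2.10]{MT}}]\label{thm:MT}
A smoothly slice Legendrian knot with $\tb=-1$ bounds a Lagrangian disk in $(B^4,\omega_\st)$ if and only if its transverse pushoff is the closure of a quasipositive braid.
\end{theorem}

\subsection{Seiberg--Witten theory}

We use monopole Floer homology over $\F=\Z/2$ \cite{KM,KMOS}, and only for integer homology spheres. A cobordism $W$ with a spin$^c$ structure $\s$ induces an $\F[U]$-linear map $\HM(W,\s)$. These maps obey the composition law and are invariant under diffeomorphisms that fix the boundary. We have $\HM(S^3)=\F[U]$.

The Fr{\o}yshov invariant $h(Y)$ records the top degree of the image of $\HM(Y)\to\overline{HM}(Y)$, normalized so that $h(S^3)=0$. It vanishes if $Y$ bounds a homology ball. We need two further facts.

\begin{enumerate}
\item[(M1)] Let $W$ be a cobordism from $Y$ to $S^3$ with $b_1=b^+=0$, and suppose $h(Y)=0$. Then there is $a\in\HM(Y)$ such that
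\[
\HM(W,\s)(a)=U^{-(c_1(\s)^2+b_2(W))/8}\quad\text{for every }\s.
\]
Indeed, take $a$ homogeneous, with nonzero image in $\overline{HM}(Y)$ of top degree. The map on $\overline{HM}$ is an isomorphism of degree $(c_1(\s)^2+b_2(W))/4$ \cite[\S 39.1]{KM}, and $\HM(S^3)$ injects into $\overline{HM}(S^3)$.

\item[(M2)] Let $Z=B^4\cup W\cup_Y V$ be closed, with $b^+(V)\ge2$, and let $\s$ have expected dimension $2d\ge0$. Then $SW(Z,\s)$ mod $2$ is the value on $U^d\,\HM(W,\s|_W)(1)$ of a linear functional that depends only on $(V,\s|_V)$ \cite[\S\S 3.5, 3.6, 27.4]{KM}.
\end{enumerate}

\begin{theorem}[Taubes \cite{Ta94,Ta96}]\label{thm:taubes}
Let $(Z,\omega)$ be a closed symplectic $4$-manifold with $b^+\ge2$ and canonical spin$^c$ structure $\s_\omega$. Then $SW(Z,\s_\omega)=\pm1$. If $SW(Z,\s_\omega+\mathrm{PD}(A))\ne0$ and $A\neq 0$, then this spin$^c$ structure has expected dimension zero. Moreover, for every compatible $J$, the class $A$ is represented by a finite union of $J$-holomorphic curves with positive multiplicities.
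\end{theorem}

For positivity of intersections, the adjunction formula, and the other standard facts about holomorphic curves, we refer to \cite{MS}.

\section{Thick knots}\label{sec:thick}

In this section we prove Theorem~\ref{thm:thick}. We begin by turning a thickening into a rotationally symmetric neighborhood. On $S^1\times\R^2$, let $\varphi$ be the circle coordinate, $\theta$ the polar angle, and $\rho$ the square of the radius.

\begin{lemma}\label{lemma:model}
Let $\Lambda$ be thickenable with $\tb(\Lambda)=n$. For some orientation of $\Lambda$ and some $\eta>0$, the positive transverse pushoff $\T$ is the core of a solid torus
\[
N\cong\bigl(\{\rho\le1+\eta\},\ \ker(d\varphi+\rho\,d\theta)\bigr)
\]
in which the longitudes $\{\theta=\mathrm{const}\}$ have slope $n+1$.
\end{lemma}

\begin{proof}
For large $m$, the thickening contains a convex torus with two dividing curves of slope $n+1/m$. This torus bounds the union of the standard neighborhood of $\Lambda$ and a basic slice \cite[\S4]{Ho}.

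In the model, the torus $\{\rho=c\}$ is linearly foliated with slope $n+1-1/c$. Perturb the tori with $c=1$ and $c=m/(m-1)$ to be convex with two dividing curves. The first bounds the standard neighborhood of a knot Legendrian isotopic to a leaf of $\{\rho=1\}$, and the two cobound a basic slice.

Standard neighborhoods are unique, and the two basic slices with given boundary slopes are exchanged by reversing both the longitude and the meridian. So for one orientation of $\Lambda$, the two solid tori of slope $n+1/m$ are contactomorphic, with $\Lambda$ corresponding to the leaf. The positive transverse pushoff of the leaf is the core $\{\rho=0\}$.
\end{proof}

\subsection{The symplectic trace}\label{subsec:trace}

We describe the handle of \cite{Gay,We} as a symplectic cut \cite{Le}, which will let us undo it explicitly.

Choose a contact form $\alpha$ for $\xi_\st$ that equals $d\varphi+\rho\,d\theta$ on $N$. Identify $\R^4-\{0\}$ with $\R_s\times S^3$ so that the radial Liouville form is $\lambda=e^s\alpha$. On $\R\times N$ we have
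\[
\lambda=x\,d\varphi+y\,d\theta,\qquad x=e^s,\quad y=e^s\rho.
\]
The function $H=x-y$ generates the circle action $\partial_\varphi-\partial_\theta$, which is free. The set $\{H\ge1\}$ lies in $\R\times\{\rho<1\}$, so it is closed in $\R^4$. This is where thickness is used.

Let $(X,\omega)$ be obtained from $\R^4$ by deleting $\{H>1\}$ and collapsing the orbits in $\{H=1\}$. These orbits form a properly embedded symplectic plane $C\subset X$, and
\begin{equation}\label{eq:uncut}
X-C=\R^4-\{H\ge1\}.
\end{equation}
The part $\{y=0,\ x\le1\}$ of the cone on $\T$ closes up to an open symplectic disk $\Delta$. It meets $C$ orthogonally at a single point $p$.

\begin{lemma}\label{lemma:trace}
Suppose $n\ne0$. Then $X$ is the completion of a strong symplectic filling $X_0$ that is diffeomorphic to the trace of $n$-surgery on $\T$. Outside $X_0$, the Liouville vector field is tangent to $C$.
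\end{lemma}

\begin{proof}
The function $s$ descends smoothly to $X-\{0\}$. Its only critical point is $p$, which has index $2$, descending manifold $\Delta$, and ascending manifold $C$. The collapsed orbits have slope $n$. So for $s_0>0$, the domain $X_0=\{s\le s_0\}$ is the trace of $n$-surgery.

The orbits link $\T$ exactly $n\neq0$ times. Hence there is a closed $1$-form $\kappa$ on $S^3-\T$ that has constant coefficients on $N-\T$ and satisfies $\kappa(\partial_\varphi-\partial_\theta)=-1$. On $\{s>0\}\subset X$, consider the primitive $\lambda+\kappa$ of $\omega$. Near $C$ it is circle-invariant, and it takes the value $H-1$ on the generator. It therefore descends smoothly to the cut, and its Liouville vector field is tangent to $C$. This vector field is $\partial_s+O(e^{-s})$. For large $s_0$ it is thus forward complete on $\{s\ge s_0\}$ and transverse to the level sets there.
\end{proof}

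\subsection{An exceptional sphere}

Let $W_-$ be the $2$-handle cobordism from $S^3$ to $S^3_{-1}(K)$, and let $e$ generate $H_2(W_-)$. For odd $k$, let $F_k$ be the map induced by the spin$^c$ structure on $W_-$ with $c_1(e)=k$. The next lemma uses the familiar device of reflecting in a $(-2)$-sphere.

\begin{lemma}\label{lemma:reflection}
If $h(S^3_{+1}(K))=0$, then $F_k(1)=U^{(k^2-1)/8}F_l(1)$ for all odd $k$ and for $l=\pm1$.
\end{lemma}

\begin{proof}
Let $W_+$ be the $(+1)$-surgery cobordism with its orientation reversed, viewed as a cobordism from $S^3_{+1}(K)$ to $S^3$. Its second homology is generated by a class $e'$ of square $-1$. Write $G_k$ for the map induced by the spin$^c$ structure with $c_1(e')=k$.

In $W_+\cup_{S^3}W_-$, the cores of the two handles glue along $K$ to an embedded sphere of square $-2$. For a suitable sign of $e'$, its class is $e-e'$. The Dehn twist along this sphere fixes the boundary and exchanges $e$ and $e'$. Hence
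\[
F_k\circ G_l=F_l\circ G_k.
\]
By (M1) there is an element $a$ with $G_l(a)=1$ and $G_k(a)=U^{(k^2-1)/8}$. Evaluating both sides on $a$ proves the lemma.
\end{proof}

Now let $n=-1$. Then $H_2(X)=\Z e$, where $e$ is the class of a Seifert surface capped off by a subdisk of $\Delta$. We have
\[
e\cdot e=-1,\qquad e\cdot C=1,\qquad \omega(e)=2\pi,
\]
the last by Stokes' theorem.

\begin{proposition}\label{prop:sphere}
If $n=-1$ and $h(S^3_{+1}(K))=0$, then $X$ contains an embedded symplectic sphere that meets $C$ exactly once, transversely and positively.
\end{proposition}

\begin{proof}
By \cite{EH02}, the boundary $Y=\partial X_0$ has a symplectic cap $V$ with $b^+(V)\ge2$. For $R>0$, form the closed symplectic manifold
\[
Z_R=X_0\cup\bigl([0,R]\times Y\bigr)\cup V.
\]
Here the middle piece is part of the end of $X$, and the form on $V$ is multiplied by $e^R$.

Let $k=c_1(\s_\omega)(e)$. For $l=\pm1$, let $\s_l$ be the spin$^c$ structure that agrees with $\s_\omega$ on $V$ and has $c_1(e)=l$. Its expected dimension is $(k^2-1)/4$. By (M2) and Lemma~\ref{lemma:reflection},
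\[
SW(Z_R,\s_l)\equiv SW(Z_R,\s_\omega)\equiv1\pmod 2.
\]
Theorem~\ref{thm:taubes} forces $k=\pm1$. Then $\s_{-k}=\s_\omega+\mathrm{PD}(ke)$, so $ke$ is represented by holomorphic curves. Since $\omega(e)>0$, we conclude that $k=1$.

Choose a compatible $J$ on $X$ that makes $C$ holomorphic and is invariant under the Liouville flow on the end. Extend it over $V$ independently of $R$. We obtain a union $E\subset Z_R$ of $J$-holomorphic curves in class $e$, of total area $2\pi$. By monotonicity, a closed $J$-holomorphic curve that meets $([R/2,R]\times Y)\cup V$ has area at least $c\,e^{R/2}$, with $c>0$ independent of $R$. Hence $E\subset X$ for large $R$.

Every closed holomorphic curve in $X$ represents a positive multiple of $e$. So $E$ is a single curve of multiplicity one. As $c_1(e)=1$ and $e\cdot e=-1$, the adjunction formula shows that $E$ is an embedded sphere. Finally $E\cdot C=1$, and positivity of intersections completes the proof.
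\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thick}]
Let $\T$ be given by Lemma~\ref{lemma:model} and $E$ by Proposition~\ref{prop:sphere}. A compactly supported Hamiltonian isotopy preserving $C$ moves the point $E\cap C$ to $p$. By \cite[Lemma 2.3]{Go}, a further symplectic isotopy of $E$, supported near $p$, makes $E$ agree with $\Delta$ near $p$ without creating intersections with $C$.

Using \eqref{eq:uncut}, set
\[
P=(E-\{p\})\cup\{y=0,\ x\ge1\}\subset\R^4.
\]
This is a properly embedded symplectic plane. Since $E$ is compact, $P$ agrees with the cone on $\T$ outside a compact set. Intersecting $P$ with a large round ball and rescaling gives a symplectic disk in $B^4$ with boundary $\T$. So $\T$ is slice, and it is quasipositive by Theorem~\ref{thm:BO}. Now Theorem~\ref{thm:MT} applies to $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The boundary of a Lagrangian disk has $\tb=-1$. It is quasipositive by Theorem~\ref{thm:MT}, and hence ribbon. Ribbon knots are slice. If $K$ is slice, then $S^3_{+1}(K)$ bounds a homology ball, so its Fr{\o}yshov invariant vanishes. Finally, by Section~\ref{subsec:tori}, $K$ has a thickenable representative with $\tb=-1$. So (4) implies (1) by Theorem~\ref{thm:thick}.
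\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
Let $g=g_4(K)$ and suppose $w(K)>2g-1$. If $g=0$, apply Theorem~\ref{thm:main}. If $g\ge1$, apply Lemma~\ref{lemma:trace} with $n=2g-1$ and cap off $X_0$ as above. The result is a closed symplectic manifold with $b^+\ge2$ that contains a genus $g$ surface of square $2g-1$. This contradicts the Seiberg--Witten adjunction inequality \cite{KM94}.
\end{proof}

\section{Quasipositivity up to concordance}\label{sec:conc}

Here we prove Theorem~\ref{thm:conc}. The starting point is Hughes' braiding theorem \cite[Theorem 1 and \S2.2]{Hu}. It says that an oriented surface in $S^3\times[0,1]$ bounded by closed braids is isotopic, relative to its boundary, to one whose regular level sets are closed braids. Passing a critical level inserts or deletes either a crossing or a split trivial strand. We use this in the following algebraic form, a variant of Hughes' braided surfaces with caps.

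\begin{lemma}\label{lemma:caps}
Let $\Sigma\subset B^4$ be a smooth oriented surface bounded by the closure of $\beta\in B_n$. For some $r\geq 0$, the braid $\iota(\beta)\in B_{n+r}$ has a factorization into bands whose braided surface is homeomorphic to $\Sigma$ with $r$ disks removed. The new boundary circles are the closures of the last $r$ strands.
\end{lemma}

\begin{proof}
Remove a small ball disjoint from $\Sigma$ and apply Hughes' theorem. Read the resulting movie from $\beta$ down to the empty braid, and let $r$ be the number of times a trivial strand is inserted.

Insert all $r$ of these strands at the start, and keep each one split until it is needed. When the movie deletes a trivial strand, keep it as a split strand instead. The new movie passes from $\iota(\beta)$ to the identity of $B_{n+r}$ by conjugations and multiplications by bands. Reading it backwards gives the factorization. Its $n+r$ disks are the minima of $\Sigma$, its bands are the saddles, and only the $r$ maxima are missing.
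\end{proof}

Each factorization into bands has a graph, whose vertices are the strands and whose edges are the transpositions of the factors. Its components correspond to those of the braided surface. The next lemma is a variant of the classical manipulations of Hurwitz systems.

\begin{lemma}\label{lemma:signs}
In a factorization of a braid into bands, the signs of the factors may be permuted arbitrarily within each component of the graph. That is, the same braid has a factorization with the same sequence of transpositions and with the permuted signs.
\end{lemma}

\begin{proof}
The Hurwitz move $(a,b)\mapsto(b,b^{-1}ab)$ on adjacent factors preserves their product and exchanges their signs. Suppose that the two transpositions share a vertex. Then three applications of the move restore both transpositions and exchange the signs.

If two such factors are not adjacent, first make them adjacent by Hurwitz moves that conjugate only the factors between them. Exchange their signs as above, and then apply the inverse moves. This restores the whole sequence of transpositions. So we can exchange the signs of any two edges with a common vertex. In a connected graph, these exchanges generate all permutations of the edges.
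\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
Let $\T$ be the closure of $\beta$. Suppose first that $\iota(\beta)x_1\cdots x_r$ is quasipositive. Its braided surface has Euler characteristic
\[
(n+r)-(e(\beta)+r)=-\slk(\T).
\]
Attaching the concordance upside down gives a surface for $\T$ with the same Euler characteristic.

Conversely, let $\Sigma$ be a surface for $\T$ with $\chi(\Sigma)=-\slk(\T)$ and no closed components. Apply Lemma~\ref{lemma:caps}. Suppose that a component $\Sigma_c$ involves $n_c$ old strands, $r_c$ new strands, $p_c$ positive bands, and $q_c$ negative bands. Then $n_c\ge1$, since $\Sigma_c$ is not closed. Forgetting the strands of the other components sends their bands to the identity and the remaining bands to bands. Therefore
\[
\slk(\partial\Sigma_c)=p_c-q_c-n_c,\qquad \chi(\Sigma_c)=n_c+2r_c-p_c-q_c.
\]
Inequality \eqref{eq:SB} gives $q_c\ge r_c$. On the other hand, $\chi(\Sigma)=-\slk(\T)$ says that $\sum q_c=\sum r_c$. So $q_c=r_c$ for every $c$.

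In each component of the graph, choose $r_c$ edges that connect every new vertex to an old one. By Lemma~\ref{lemma:signs}, we may assume that these are exactly the negative factors. Move them to the right end by Hurwitz moves that conjugate only positive factors. This gives
\[
\iota(\beta)=Q\,x_r^{-1}\cdots x_1^{-1},
\]
where $Q$ is quasipositive and $x_1,\dots,x_r$ is a fusion.
\end{proof}

\section{Removing one cap}\label{sec:onecap}

In this section we prove Theorem~\ref{thm:onecap}. We realize the negative band by a conical singularity on a symplectic surface, and we cap off the last strand with an exceptional sphere. A holomorphic representative of that sphere is forced through the singularity. Blowing it down then removes both.

\subsection{A symplectic surface with one cone point}

We repeatedly use the following fact. An annulus swept out by free orbits of a Hamiltonian circle action is symplectic exactly when the moment map has no critical points on it.

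Let $X$ now be the blow-up of $\C^2_{(z,w)}$ at the origin, with exceptional curve $E_0$ in class $e$. The function $\zeta=z/w$ defines a holomorphic map $X\to\C P^1$. Set $F=\{\zeta=0\}$ and $v=w-1$, and let $o$ be the point $\zeta=v=0$.

Choose a K\"ahler form $\omega$ that is standard outside a compact set and invariant under rotation of $z$. After modifying a local potential, we may assume that $\omega$ is the standard form in the coordinates $(\zeta,v)$ near $o$. For small $c>0$, consider the cone
\begin{equation}\label{eq:cone}
\{\arg\zeta+2\arg v=0,\ \ |v|=c|\zeta|\}.
\end{equation}
It is invariant under the circle action whose moment map is a multiple of $2|\zeta|^2-|v|^2$, so it is symplectic away from $o$. Over a circle $\{|\zeta|=\mathrm{const}\}$ it traces out the braid $\sigma_1^{-1}$.

\begin{lemma}\label{lemma:surface}
Let $\beta$ be as in Theorem~\ref{thm:onecap}, with transverse closure $\T$. There is a properly embedded surface $\Sigma\subset X$ without closed components such that:
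\begin{enumerate}
\item $\Sigma$ agrees with \eqref{eq:cone} near $o$, and is smooth and symplectic elsewhere;
\item near each other point of $\Sigma\cap F$, it has the form $\{v=\mathrm{const}\}$;
\item outside a compact set, it is the cone on $\T$ and is disjoint from $F$;
\item $e\cdot\Sigma=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize the given factorization by a braided surface near $o$, lying over a small disk $\{|\zeta|\le\eta\}$. Use holomorphic local models at the positive branch points, and place these away from $\zeta=0$. Use \eqref{eq:cone} for the negative band, and make the other sheets constant near $\zeta=0$. Near $|\zeta|=\eta$, arrange that the last sheet is $\{v=-2\eta'\}$ and that the others lie in $\{|v|<\eta'\}$, for some $\eta'>0$. After shrinking the $v$-direction enough, this surface is symplectic.

Continue the first $n$ sheets outward as a $C^1$-small multigraph over the symplectic annulus $\{w=g(|z|),\ |z|\ge\eta\}$. Here $g$ is real-valued, equal to $1$ on a long initial interval, and eventually $0$. We may do this so that the end is the cone on $\T$.

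Continue the last sheet as a rotation-invariant annulus, along which $w$ moves to $0$ through real values while the moment map strictly increases. For small $\eta$, the initial value of the moment map is less than its maximum on $E_0$. So the annulus can be made to merge smoothly into $E_0$, and we close it off with the disk $E_0-D_0$, where $D_0$ is a disk around $E_0\cap F$.

Call the result $\Sigma$. It has no closed component, since some band joins the last sheet to another sheet. The cycle $\Sigma-E_0$ is obtained by closing off the annulus with $-D_0$ instead. Retracting the annulus moves this cycle off $E_0$. Hence $e\cdot\Sigma=e\cdot e=-1$.
\end{proof}

Choose $b>0$ so that the bidisk $\{|\zeta|,|v|\le3b\}$ lies in the standard chart and meets $\Sigma$ only in the cone. Choose $\delta\ll b$ so that the part of $\Sigma$ over $\{|\zeta|\le2\delta\}$ consists of the cone and of constant sheets.

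For $0<\ve\ll\delta^3$, replace the tip of the cone by an invariant annulus as follows. The annulus begins with the holomorphic piece
\[
\{\zeta v^2=\ve,\ \ |v|\le b,\ \ |\zeta|\le2\delta\}.
\]
It then rejoins the cone inside the bidisk, with both $|\zeta|$ and $2|\zeta|^2-|v|^2$ increasing. Call the resulting symplectic surface $\Sigma^+$. It has one boundary circle, at $|v|=b$. Let $D$ be the straight cone from this circle to $o$. Then $\Sigma^+\cup D$ is homologous to $\Sigma$, and
\[
D\subset\{|\zeta|\le\ve/b^2,\ |v|\le b\}.
\]

\begin{lemma}\label{lemma:section}
There is $\delta_2\in(0,\delta)$ with the following property. For all small $\ve$, there is an embedded symplectic sphere $E$ in class $e$ that is disjoint from $\Sigma^+$. Over $\{|\zeta|\le\delta\}$ it is the graph $v=f(\zeta)$ of a holomorphic function, and
\[
|f(\zeta)|\le2b,\qquad |\zeta|\,|f(\zeta)|^2\le\ve/4\qquad\text{for }|\zeta|\le\delta_2.
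\]
\end{lemma}

\begin{proof}
Choose a tame $J$ that makes $\Sigma^+$ holomorphic and equals the complex structure of $X$ on $\{|\zeta|\le\delta\}$. Outside a fixed compact set, we take $J$ to be dilation-invariant and independent of $\ve$.

Join the complex structure of $X$ to $J$ through tame structures that are dilation-invariant at infinity. Spheres in class $e$ meet $E_0$ and have fixed area, so by monotonicity they stay in a compact set. They cannot bubble, because $H_2(X)=\Z e$. They are embedded by adjunction, and they are automatically regular. So $E_0$ continues to an embedded $J$-sphere $E$. By monotonicity again, $E$ lies in a compact set independent of $\ve$.

Since $e\cdot F=1$, the part of $E$ over $\{|\zeta|\le\delta\}$ is the graph of a holomorphic function $f$, which is bounded independently of $\ve$. Every component of $\Sigma^+$ is unbounded, so $E$ meets $\Sigma^+$ only in isolated points, all positive. As $E\cdot(\Sigma^+\cup D)=-1$, the sphere $E$ must meet $D$. Thus $|f|\le b$ at some point with $|\zeta|\le\ve/b^2$. By the Cauchy estimates there is $\delta_1\in(0,\delta/2)$, independent of small $\ve$, such that $|f|\le2b$ on $\{|\zeta|\le2\delta_1\}$.

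Pick a radius $\delta'\in[\delta_1,2\delta_1]$ at which $\zeta f^2-\ve$ has no zeros. The part of $\Sigma^+\cup D$ in $\{|\zeta|\le\delta',\ |v|\le3b\}$ is bounded by the closed braid $v^2=\ve/\zeta$. Its intersection number with $E$ is the linking number of the two boundaries, which is the winding number of $f^2-\ve/\zeta$ along $|\zeta|=\delta'$. By the argument principle, this equals
\[
\#\{\text{zeros of }\zeta f^2-\ve\text{ in }|\zeta|<\delta'\}-1.
\]
All other intersections are positive, and the total is $-1$. So $\zeta f^2-\ve$ has no zeros in this disk, and $E\cap\Sigma^+=\emptyset$.

It follows that $\psi(t)=t\,f(t^2)/\sqrt\ve$ is holomorphic on $\{|t|^2<\delta_1\}$, omits the values $\pm1$, and vanishes at $0$. Such functions form a normal family by Montel's theorem. Hence $|\psi|\le1/2$ on $\{|t|^2\le\delta_2\}$, for some $\delta_2<\delta_1$ that depends only on $\delta_1$.
\end{proof}

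\subsection{Inflating and blowing down}

\begin{proof}[Proof of Theorem~\ref{thm:onecap}]
Fix $\ve$ as in Lemma~\ref{lemma:section}, with $\ve/b^2<\delta_2/8$.

\medskip
\textsc{Step 1:} \textit{Straighten $E$ and concentrate its area.}
\medskip

Replace $f$ by $\chi f$, where $\chi$ takes values in $[0,1]$, vanishes for $|\zeta|\le\delta_2/2$, and equals $1$ for $|\zeta|\ge3\delta_2/4$. By the bounds in Lemma~\ref{lemma:section}, the new sphere $E'$ is still disjoint from $\Sigma^+$.

Let $\tau_0$ and $\tau_1$ be nonnegative rotation-invariant $2$-forms on the $\zeta$-plane. We take $\tau_0$ supported in $\{\delta_2/3<|\zeta|<\delta_2\}$, and large enough that $\omega+\zeta^*\tau_0$ is positive on $E'$. We take $\tau_1$ supported in $\{\delta_2/8<|\zeta|<\delta_2/4\}$, with integral $1$. For $t>0$, set
\[
\omega_t=\omega+\zeta^*(\tau_0+t\tau_1).
\]
This form is K\"ahler. Both $E'$ and $\Sigma^+$ are symplectic for it, the latter because it is holomorphic over the support of $\tau_0+\tau_1$.

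On the end of $X$, the added term is pulled back from $S^3$, so it has a dilation-invariant primitive. Cut this primitive off between the radii $R$ and $2R$. There the added term has size $O(R^{-2})$ relative to $\omega$. So for large $R$ we obtain a symplectic form, still called $\omega_t$, that is standard at infinity and for which $E'$ and $\Sigma^+$ are symplectic.

\medskip
\textsc{Step 2:} \textit{Blow down $E'$ in toric coordinates.}
\medskip

Let $A=\omega_t(E')$. On the bidisk $P=\{|\zeta|\le\delta_2/2,\ |v|\le3b\}$, the form $\omega_t$ is a sum of rotation-invariant area forms, and $E'\cap P=\{v=0\}$. Let $x<A$ be the $\omega_t$-area of the $\zeta$-disk of radius $|\zeta|$, and let $y=\pi|v|^2$. Define $\Phi=(u_1,u_2):P-E'\to\C^2$ by
\[
\pi|u_1|^2=x,\quad \pi|u_2|^2=A-x+y,\quad \arg u_1=\arg\zeta+\arg v,\quad \arg u_2=\arg v.
\]
This is a symplectic embedding into the complement of the closed ball $B(A)$ of capacity $A$. It extends over $E'\cap P$ to the usual toric chart on the blow-up of size $A$.

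By the relative symplectic neighborhood theorem, we may identify a neighborhood of $E'$ with a neighborhood of the exceptional curve in that blow-up, by a map that agrees with $\Phi$ on a slightly smaller bidisk. Use this identification to form the blow-down
\[
\bar X=(X-E')\cup B(A).
\]
The coordinates $(u_1,u_2)$ are then Darboux coordinates on the union of $B(A)$ with the rest of that bidisk.

\medskip
\textsc{Step 3:} \textit{Close up $\Sigma^+$.}
\medskip

In the new coordinates, $\Sigma^+\cap P$ lies in $\{\arg u_1+\arg u_2=0\}$. It is invariant under the circle action with moment map
\[
\mu=\pi(|u_1|^2-|u_2|^2)=2x-A-y,
\]
and $\mu$ increases along it with $|\zeta|$. Let $\gamma\subset\Sigma^+\cap P$ be the orbit with $|\zeta|=\delta_2/3$. On $\gamma$, the quantities $x-t$, $A-t$, and $y$ do not depend on $t$. So $\mu|_\gamma>0$ for large $t$, and we fix such a $t$.

The straight cone from $\gamma$ to the origin is then a disk in a plane $\{u_2=c'\bar u_1\}$ with $0<c'<1$. It is smooth and symplectic. Along it, $x$ and $y$ do not exceed their values on $\gamma$. So it lies in our chart, and it misses the part of $\Sigma^+$ outside $\gamma$. Replace the part of $\Sigma^+$ inside $\gamma$ by this disk, and round the corner invariantly, keeping $\mu$ increasing. We obtain a smooth embedded symplectic surface in $\bar X$ that equals the cone on $\T$ at infinity.

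The manifold $\bar X$ is standard at infinity and has $H_2(\bar X)=0$. By Gromov's theorem \cite{Gr}, in the form of \cite[Theorem 9.4.2]{MS}, it is symplectomorphic to $\R^4$ by a map that is the identity outside a compact set. So $\T$ bounds a symplectic surface in a large ball, and $\beta$ is quasipositive by Theorem~\ref{thm:BO}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:markov}]
If $\beta'$ is quasipositive, then $\iota(\beta)\sigma_n^{-1}$ is a product of bands of which exactly one is negative. Multiplying by $\sigma_n$ gives a factorization of $\iota(\beta)$ as in Theorem~\ref{thm:onecap}. The converse follows by symmetry.
\end{proof}

\begin{remark}
By induction, Theorem~\ref{thm:onecap} answers Question~\ref{q:cancel} whenever each $x_j$ lies in $B_{n+j}$ and has an end on strand $n+j$. For a general fusion, the construction gives $r$ cone points and $r$ exceptional spheres. A sphere may then pass through several cone points and compensate by meeting $\Sigma^+$ positively. We do not know how to exclude this.
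\end{remark}

\end{document}
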